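\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathop{\rm E}\nolimits}
\newcommand{\St}{\mathop{\rm St}\nolimits}
\newcommand{\diam}{\mathop{\rm diam}\nolimits}
\newcommand{\proofend}{\hfill$\square$\medskip}

\title{On growth and drift for the first Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be the first Grigorchuk group and let $l$ be the word length with
respect to its standard generators $a,b,c,d$. Fix a symmetric probability
measure $\mu$ on $G$ whose support is finite and generates $G$. We study the
{\it growth function}
$$
v(r)=\#\{g\in G:\ l(g)\le r\}
$$
and the {\it drift}
$$
L(n)=\sum_{g\in G} l(g)\,\mu^{*n}(g).
$$
A change of generators affects only the constants in the estimates below.
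Let $\eta$ be the real root of $\eta^3+\eta^2+\eta=2$ and put
$$
\lambda=\frac{2}{\eta}=2.467\ldots,\qquad
\alpha=\frac{\ln 2}{\ln\lambda}=0.767\ldots,\qquad
\beta=\frac{1}{2\alpha}=0.651\ldots
$$

Grigorchuk \cite{Gr} proved that $G$ has intermediate growth, and Bartholdi
\cite{Ba} obtained the bound $v(r)\le\exp(Cr^\alpha)$. Bartholdi and Erschler
\cite{BE} showed that certain permutational wreath products over $G$ grow
exactly like $\exp(r^\alpha)$. For $G$ itself, the best lower bound we know of
is that of Erschler and Zheng \cite{EZ}. Using random walks with nontrivial
Poisson boundary, they proved that
$v(r)\ge\exp(c_\varepsilon r^{\alpha-\varepsilon})$ for every
$\varepsilon>0$. This identifies the exponent but leaves the growth type of
$G$ undetermined.

For the drift, the exponent itself has been unknown. Erschler \cite{Er2} found
that the walk on $G$ is not diffusive. The current bounds, as recorded in
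\cite{Go}, are of order $n^\beta$ from below and $n^{3/4}$ from above.

We determine the growth type of $G$ and the exponent of its drift. Namely,
$$
\exp(c_1r^\alpha)\le v(r)\le \exp(c_2r^\alpha)
\qquad\mbox{and}\qquad
c_1n^\beta\le L(n)\le c_2(n\ln n)^\beta .
$$
The new inequalities are the lower bound for $v$ and the upper bound for $L$.
We also show that the quotient of $G$ by the stabilizer of level $k$ has
diameter of order $\lambda^k$. Earlier, Bradford \cite{Br} bounded these
diameters, for all generating sets at once, by a power of the logarithm of
the order of the quotient. Our proofs do not use \cite{EZ}.

Our approach resembles the method by which Erschler \cite{Er1} computes the drift in
iterated wreath products. There an element is read as a configuration of lamps,
its length is estimated from the values of the lamps, and each lamp is
controlled by the visits of the walk to its site. For us the sites are the
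vertices of a level of the binary tree, and the lamps are the sections at these
vertices. The difficulty is in the length estimate. Level $k$ has $2^k$ sites,
and changing a single lamp already takes about $2^k$ steps. We show that all
the lamps can nevertheless be set to prescribed bounded values in
$O(\lambda^k)$ steps.

Two known devices enter this estimate. The substitution of Bartholdi and
Erschler \cite{BE}, which is also used in \cite{EZ}, gives short words for
constant configurations. The double commutator of Lemma 2 is the one familiar
from the study of normal subgroups of branch groups. The new step is the
recursion of Lemma 3, which passes from constant configurations to arbitrary
ones.

Section 2 fixes the notation and states an auxiliary lemma, whose proof is
postponed to the Appendix.

In Section 3 we bound the lengths of lamp configurations.

In Section 4 we deduce the estimates for the growth, for the elements of a
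given depth and for the diameters.

In Section 5 we apply these estimates to the random walk.

\section{An auxiliary lemma}

Let $X=\{0,1\}$. The vertices of the binary tree are the finite words over $X$,
and $X^k$ is its $k$-th level. Automorphisms act on the left. The
{\it section} $g_u$ of $g$ at a vertex $u$ is defined by
$g(uw)=g(u)g_u(w)$, so that
$$
(gh)_u=g_{h(u)}h_u .
$$
An automorphism that fixes the first level is written as $(g_0,g_1)$. The
generator $a$ changes the first letter of a word, and
$$
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
$$
The generators are involutions, and $\{1,b,c,d\}$ is a Klein four-group. Let
$\St(k)$ be the subgroup of $G$ that fixes $X^k$ pointwise. We write
$[g,h]=ghg^{-1}h^{-1}$.

For $S\subset X^k$ and an automorphism $y$, let $S*y$ be the automorphism that
fixes $X^k$ pointwise, has section $y$ at the vertices of $S$, and has trivial
sections at the other vertices of $X^k$. We write $w*y$ if $S=\{w\}$. The map
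$y\mapsto S*y$ is a homomorphism, and $S*(w*y)=(Sw)*y$. Put
$$
x=[a,b]=abab=(ca,ac),
$$
and let $K$ be the normal closure of $x$ in $G$. Observe that $x$ moves every
vertex of $X^2$, and hence every vertex of each deeper level.

We use the following known facts. For (F1) and (F2) see
\cite[Chapter VIII]{dlH}. Fact (F3) is the theorem of \cite{Ba}.

\begin{itemize}
\item[(F1)] The sections of $g\in G$ belong to $G$, and
$l(g_0),\,l(g_1)\le (l(g)+1)/2$.
\item[(F2)] The subgroup $K\subset\St(1)$ has index $16$ in $G$ and is
generated by $x$, $0*x$ and $1*x$. It contains
$K\times K=\{(y,z):y,z\in K\}$ as a subgroup of finite index. In particular,
$S*y\in K$ for all $y\in K$ and all $S\subset X^k$.
\item[(F3)] There is $C$ such that $v(r)\le\exp(Cr^\alpha)$ for all $r\ge1$.
\end{itemize}

An infinite word $\xi$ over $X$ is {\it singular} for $g$ if $g_u\ne1$ for
every finite prefix $u$ of $\xi$. Otherwise $g_u=1$ for all sufficiently long
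prefixes. Let $N(g)$ be the number of words that are singular for $g$.

\begin{lemma}
\begin{enumerate}
\item For every $y\in K$ there is $C_y$ such that
$$
l(X^k*y)\le C_y\lambda^k\qquad\mbox{for all }k\ge0.
$$
\item For every $w\in X^2$ there are $y,z\in K$ such that $[y,z]=w*x$.
\item There is $C$ such that $N(g)\le C\,l(g)^\alpha$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} See the Appendix. Part 3 is needed only for the lower
bound on the drift.

\section{Lengths of some lamp configurations}

We think of $S*x$ as the configuration in which the lamps of $S$ are on. The
next lemma moves such a configuration down the tree. The point is that $S*x$
is used only four times, however far down we go.

\begin{lemma}
Let $S\subset X^k$, let $w$ be a word of length at least $2$, and let
$y,z\in K$. Put
$$
Y=X^k*(w*y),\qquad Z=X^k*(w*z).
$$
Then
$$
\big[[Y,S*x],Z\big]=(Sw)*[y,z].
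$$
Consequently
$$
l\big((Sw)*[y,z]\big)\le 4\,l(S*x)+4\,l(Y)+2\,l(Z).
$$
\end{lemma}

\noindent{\bf Proof.}
All the elements involved fix $X^k$ pointwise, so we may compare their sections
at each $u\in X^k$. If $u\notin S$, both sides have trivial section.

If $u\in S$, the section of the left-hand side is $[[w*y,x],w*z]$. We have
$$
[w*y,x]=(w*y)\,h,\qquad\mbox{where}\quad h=x\,(w*y)^{-1}x^{-1}.
$$
The element $h$ is supported in the subtree below $x(w)$, and $x(w)\neq w$.
Therefore $h$ commutes with $w*y$ and with $w*z$. The section is thus equal to
$[w*y,w*z]=w*[y,z]$, as required. The bound on the length follows by expanding
the commutators.
\proofend

\begin{lemma}
There is $C$ such that for every $k\ge0$ and every $S\subset X^k$
$$
l(S*x)\le C\lambda^k .
$$
\end{lemma}

\noindent{\bf Proof.}
Let
$$
P(k)=\max_{S\subset X^k}l(S*x).
$$
Since $\lambda>2$, we can fix an integer $j\ge4$ such that
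$$
4\cdot2^j\le\lambda^j/2 .
$$

Take $t\in X^j$ and write $t=ww'$ with $w'\in X^2$. The word $w$ has length at
least $2$. By Lemma 1(2) there are $y,z\in K$ with $[y,z]=w'*x$. Then
$$
(Sw)*[y,z]=(St)*x\qquad\mbox{for every }S\subset X^k .
$$
The elements $w*y$ and $w*z$ lie in $K$ and depend only on $t$, which takes
finitely many values. Hence Lemma 1(1) and Lemma 2 give a constant $A$,
independent of $k$, $S$ and $t$, such that
$$
l\big((St)*x\big)\le 4P(k)+A\lambda^k .
$$

Now let $U\subset X^{k+j}$ be arbitrary, and put $S_t=\{u\in X^k: ut\in U\}$
for $t\in X^j$. The set $U$ is the disjoint union of the sets $S_tt$, so
$$
U*x=\prod_{t\in X^j}(S_tt)*x .
$$
It follows that
$$
P(k+j)\le 2^j\big(4P(k)+A\lambda^k\big).
$$
By the choice of $j$, this implies
$$
\frac{P(k+j)}{\lambda^{k+j}}\le\frac12\,\frac{P(k)}{\lambda^k}+A .
$$
By induction, $P(k)/\lambda^k$ never exceeds the largest of the numbers $2A$
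and $P(i)/\lambda^i$, $0\le i<j$.
\proofend

\begin{corollary}
For every finite set $F\subset K$ there is $C_F$ with the following property.
If an automorphism $g$ fixes $X^k$ pointwise and $g_u\in F$ for all
$u\in X^k$, then $g\in K$ and $l(g)\le C_F\lambda^k$.
\end{corollary}

\noindent{\bf Proof.}
We have $g=\prod_{y\in F}S_y*y$, where $S_y=\{u\in X^k: g_u=y\}$. By (F2), we
can write each $y\in F$ as a fixed word in $x$, $0*x$, $1*x$ and their
inverses. Then $S_y*y$ is the same word in $S_y*x$, $(S_y0)*x$ and $(S_y1)*x$.
By Lemma 3, each of these three elements has length at most $C\lambda^{k+1}$.
\proofend

\section{Main result}

\begin{definition}
An element $g\in G$ has depth at most $k$ if $g_u\in\{1,a,b,c,d\}$ for every
$u\in X^k$.
\end{definition}

The following lemma builds an arbitrary element of $G$ one level at a time.

\begin{lemma}
There are constants $C$ and $D$ such that for every $g\in G$ and every $k\ge0$
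one can find $q_k\in G$ with the following properties:
\begin{enumerate}
\item $q_k^{-1}g\in\St(k)$, and all sections of $q_k^{-1}g$ at level $k$ lie
in $K$;
\item all sections of $q_k$ at level $k$ have length at most $D+1$;
\item $l(q_k)\le C\lambda^k$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Choose finite sets $F_0\subset G$ and $F\subset K$ such that $G=F_0K$ and
$K=F\,(K\times K)$. Let $D$ be the largest length of an element of
$F_0\cup F$. Take $q_0\in F_0$ with $q_0^{-1}g\in K$.

Suppose that $q_k$ has properties 1 and 2, and put $h=q_k^{-1}g$. For each
$u\in X^k$ choose $f_u\in F$ with $f_u^{-1}h_u\in K\times K$. Let $f$ be the
automorphism that fixes $X^k$ pointwise and has sections $f_u$. Put
$$
q_{k+1}=q_kf .
$$
Then $q_{k+1}^{-1}g=f^{-1}h$ has property 1 at level $k+1$. The sections of
$q_{k+1}$ at level $k$ have length at most $2D+1$. By (F1), its sections at
level $k+1$ have length at most $D+1$, which is property 2.

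Finally, $l(f)\le C_F\lambda^k$ by Corollary 1. Therefore
$$
l(q_k)\le D+C_F(1+\lambda+\dots+\lambda^{k-1})\le C\lambda^k .
$$
\proofend

\begin{theorem}
There are positive constants $c_1,c_2$ for which the following statements hold.
\begin{enumerate}
\item For all $r\ge1$
$$
\exp(c_1r^\alpha)\le v(r)\le\exp(c_2r^\alpha).
$$
\item Every element of depth at most $k$ has length at most $c_2\lambda^k$.
\item For all $k\ge1$, the diameter of $G/\St(k)$ with respect to $a,b,c,d$
satisfies
$$
c_1\lambda^k\le\diam\big(G/\St(k)\big)\le c_2\lambda^k .
$$
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.}
\begin{enumerate}
\item
The upper bound is (F3). The elements $S*x$, $S\subset X^k$, are pairwise
distinct. So, with the constant $C$ of Lemma 3,
$$
v(C\lambda^k)\ge 2^{2^k}.
$$
If $C\lambda^k\le r<C\lambda^{k+1}$, then
$$
\ln v(r)\ge 2^k\ln2=\lambda^{k\alpha}\ln 2\ge(C\lambda)^{-\alpha}r^\alpha\ln2 .
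$$
The values $1\le r<C$ are covered by decreasing the constant.

\item
Let $g$ have depth at most $k$, and take $q_k$ from Lemma 4. The element
$q_k^{-1}g$ fixes $X^k$ pointwise. Its sections at level $k$ belong to the
finite set $\{y\in K: l(y)\le D+2\}$, which depends neither on $g$ nor on $k$.
By Corollary 1, $l(q_k^{-1}g)\le C'\lambda^k$. Hence
$l(g)\le(C+C')\lambda^k$.

\item
By Lemma 4, every coset of $\St(k)$ contains an element of length at most
$C\lambda^k$. For the lower bound we may assume that $k\ge2$. The elements
$S*x$, $S\subset X^{k-2}$, induce distinct permutations of $X^k$. So the
diameter $\delta$ satisfies $v(\delta)\ge2^{2^{k-2}}$, and (F3) gives
$\delta\ge c_1\lambda^k$.
\proofend
\end{enumerate}

\section{Estimates of the drift}

Let $s_1,s_2,\ldots$ be independent with law $\mu$. Put $W_0=1$ and
$W_n=s_n\cdots s_1$, so that $W_n$ has law $\mu^{*n}$. If $G$ acts on a
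countable set, then $W_nu$ is a Markov chain on that set. Its transition
probabilities $p(u,u')$ are symmetric because $\mu$ is symmetric. We use two
classical estimates for chains with $p(u,u')=p(u',u)$.

\begin{itemize}
\item[(M1)] (Varopoulos and Carne, see \cite{Ca}.) If at least $\delta$ steps
are needed to go from $u$ to $u'$, then
$p^{(m)}(u,u')\le2\exp(-\delta^2/(2m))$ for all $m\ge1$.
\item[(M2)] (See \cite[\S14]{Wo}.) If the chain is irreducible, the state space
is infinite, and the nonzero transition probabilities are bounded away from
$0$, then $p^{(m)}(u,u)\le C/\sqrt m$ for all $m\ge1$.
\end{itemize}

Let $k\ge1$. All sections of $a$ at level $k$ are trivial. A generator
$s\in\{b,c,d\}$ fixes the two vertices $1^k$ and $1^{k-1}0$, and its sections
at level $k$ are
\begin{equation}\label{sections}
s_{1^k}\in\{b,c,d\},\qquad s_{1^{k-1}0}\in\{1,a\},\qquad
s_u=1\ \mbox{ for all other }u\in X^k .
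\end{equation}
Let $\Gamma_k$ be the graph on $X^k$ in which $u$ is joined to its images under
the four generators, with loops and multiple edges ignored. By
(\ref{sections}), $\Gamma_{k+1}$ consists of two copies of $\Gamma_k$, with an
edge between the two copies of $1^{k-1}0$. By induction, $\Gamma_k$ is a path
with $2^k$ vertices whose ends are $1^k$ and $1^{k-1}0$.

Thus a lamp at level $k$ changes only when its site is carried to an end of
this path. The next lemma uses a Gaussian bound along orbits, as is done for
entropy estimates in \cite{MB}. Let $R$ be the largest length of an element in
the support of $\mu$.

\begin{lemma}
Let $n\ge2$, and let $k$ be the least integer such that
$2^k\ge8R\sqrt{n\ln n}$. Then
$$
\Pr[\,W_n\mbox{ has depth at most }k\,]\ge1-Cn^{-4},
$$
where $C$ depends only on $R$.
\end{lemma}

\noindent{\bf Proof.}
Write each increment as a word of length at most $R$ in $a,b,c,d$. Apply the
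resulting letters one at a time to a vertex $u\in X^k$. This gives a trajectory
in $\Gamma_k$, and $(W_n)_u$ is the product of the sections of the letters
along this trajectory. By (\ref{sections}), if the trajectory misses
$1^{k-1}0$, then $(W_n)_u\in\{1,b,c,d\}$. If it misses $1^k$, then
$(W_n)_u\in\{1,a\}$.

Suppose that $W_n$ does not have depth at most $k$. Then the trajectory of some
$u$ visits both ends of $\Gamma_k$. Every point of this trajectory is within
distance $R$ of one of the points $W_0u,\ldots,W_nu$. Since $2^k\ge9R$, there
are times $0\le t<t'\le n$ and vertices $w,w'\in X^k$ such that
$$
s_{t'}\cdots s_{t+1}w=w',\qquad
{\rm dist}_{\Gamma_k}(w,w')\ge2^k-1-2R\ge2^{k-1}.
$$
One step of the chain covers distance at most $R$. So, for fixed $t,t',w,w'$,
(M1) bounds the probability of this event by
$$
2\exp\Big(-\frac{4^{k-1}}{2R^2n}\Big)\le2n^{-8}.
$$
There are at most $n^24^k\le256R^2n^3\ln n$ such quadruples, and a union bound
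proves the lemma.
\proofend

For the opposite inequality we count lamps by means of local times and the
range, as in \cite{Er1}. The resulting lower bound for $L(n)$ is known (see
\cite{Er2,Go}); we include a proof that applies to every $\mu$.

\begin{lemma}
There is $c_0>0$ such that $\E N(W_n)\ge c_0\sqrt n$ for all sufficiently
large $n$.
\end{lemma}

\noindent{\bf Proof.}
Let $\rho=111\ldots$, and let $O$ be the orbit of $\rho$. This orbit is
infinite because every graph $\Gamma_k$ is connected. For $\xi\in O$ and
$m\ge1$, define the local time
$$
\theta_\xi^{(m)}=\#\{0\le t\le m:\ W_t\xi=\rho\}.
$$
Each $W_t$ is a permutation of $O$, so $\sum_\xi\theta_\xi^{(m)}=m+1$. By the
strong Markov property and (M2),
$$
\E\theta_\xi^{(m)}\le\Pr[\theta_\xi^{(m)}>0]\,\E\theta_\rho^{(m)}
\le C\sqrt m\,\Pr[\theta_\xi^{(m)}>0].
$$
Summation over $\xi$ gives
\begin{equation}\label{range}
\sum_{\xi\in O}\Pr[\theta_\xi^{(m)}>0]\ge\sqrt m/C .
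\end{equation}

Since $bc=d$, at least one element $s\in\{b,c,d\}$ is a product of an even
number $i$ of elements of the support of $\mu$. By symmetry, the identity is
also a product of $i$ such elements. Hence
$$
p=\min\{\mu^{*i}(s),\mu^{*i}(1)\}>0 .
$$

Fix $\xi\in O$ and $t\le n-i$. Write $W_n=h\,g\,W_t$, where
$g=s_{t+i}\cdots s_{t+1}$ and $h=s_n\cdots s_{t+i+1}$. Condition on $h$ and on
$s_1,\ldots,s_t$, and suppose that $t$ is the first time at which
$W_t\xi=\rho$. The conditional law of $g$ is $\mu^{*i}$. If $u$ is the prefix
of $\xi$ of length $k$, then
$$
(hW_t)_u=h_{1^k}(W_t)_u,\qquad (hsW_t)_u=h_{1^k}\,s_{1^k}\,(W_t)_u .
$$
As $s_{1^k}\ne1$, these two sections cannot both be trivial. This is so for
every $k$, so $\xi$ is singular for at least one of $hW_t$ and $hsW_t$.
Summing over $t$, we get
$$
\Pr[\xi\mbox{ is singular for }W_n]\ge p\,\Pr[\theta_\xi^{(n-i)}>0].
$$
It remains to sum over $\xi\in O$ and apply (\ref{range}).
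\proofend

\begin{theorem}
Let $\mu$ be a symmetric probability measure with finite generating support on
the first Grigorchuk group. There are positive constants $c_1,c_2$ such that
for all $n\ge2$
$$
c_1n^\beta\le L(n)\le c_2(n\ln n)^\beta .
$$
In particular,
$$
\lim_{n\to\infty}\frac{\ln L(n)}{\ln n}=\frac{\ln\lambda}{\ln4}=0.651\ldots
$$
\end{theorem}

\noindent{\bf Proof.}
Take $k$ as in Lemma 5. We always have $l(W_n)\le Rn$. By Theorem 1(2),
$l(W_n)\le C'\lambda^k$ whenever $W_n$ has depth at most $k$. Hence
$$
L(n)\le C'\lambda^k+Rn\cdot Cn^{-4}.
$$
Since $\lambda^k=(4^k)^\beta\le(256R^2n\ln n)^\beta$, the upper bound follows.

By Lemma 6, Lemma 1(3) and the concavity of $r^\alpha$, for large $n$
$$
c_0\sqrt n\le\E N(W_n)\le C\E\big[l(W_n)^\alpha\big]\le C\,L(n)^\alpha .
$$
This gives the lower bound for large $n$. The remaining values are covered by
decreasing $c_1$, because $L(n)>0$ for every $n\ge1$.
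\proofend

The factor $(\ln n)^\beta$ arises because Lemma 5 controls all the lamps
simultaneously. We do not know whether it can be removed.

\appendix
\section{Proof of the auxiliary lemma}

\begin{enumerate}
\item
Let $\Phi$ be the free group on the letters $B,C,D$. Let $\omega\mapsto\bar\omega$ be the
homomorphism $\Phi\to G$ given by
$$
\bar B=ab,\qquad\bar C=ac,\qquad\bar D=ad .
$$
Its image contains $(ab)^{-1}ac=d$ and $(ab)^{-1}ad=c$, and therefore also $b$
and $a$. So it is surjective. Following \cite{BE}, consider the endomorphism
$\zeta$ of $\Phi$ defined by
$$
\zeta(B)=BDC,\qquad\zeta(C)=BB,\qquad\zeta(D)=CC .
$$
Give $B^{\pm1},C^{\pm1},D^{\pm1}$ the weights $1,\eta,\eta^2$ respectively.
Since
$$
1+\eta^2+\eta=\lambda,\qquad 2=\lambda\eta,\qquad 2\eta=\lambda\eta^2,
$$
the substitution $\zeta$ multiplies the weight of a word by $\lambda$ before
any cancellation. Thus for each $\omega\in\Phi$ there is $C_\omega$ such that
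\begin{equation}\label{zetalength}
l\big(\overline{\zeta^k(\omega)}\big)\le C_\omega\lambda^k
\qquad\mbox{for all }k\ge0 .
\end{equation}

Let $\sigma$ be the tree automorphism $(a,a)\,a$. It is an involution, and it
commutes with $(aga,g)$ for every $g$. Let $e(\omega)$ be the exponent sum of
$B$ in $\omega$. We claim that
\begin{equation}\label{zeta}
\overline{\zeta(\omega)}=(a\bar\omega a,\bar\omega)\,\sigma^{e(\omega)} .
\end{equation}
Both sides are homomorphisms in $\omega$, so it is enough to check the three
letters. Using $a(g_0,g_1)a=(g_1,g_0)$, we find
\begin{align*}
\overline{\zeta(B)}&=(aba)\,d\,(aca)\,a=(c,a)(1,b)(d,a)\,a=(b,aba)\,a=(ba,ab)\,\sigma,\\
\overline{\zeta(C)}&=(aba)\,b=(c,a)(a,c)=(ca,ac),\\
\overline{\zeta(D)}&=(aca)\,c=(d,a)(a,d)=(da,ad).
\end{align*}
This proves (\ref{zeta}).

Now let $y\in K$. Then $(y,y)\in K\subset[G,G]$, so $(y,y)=\bar\omega$ for some
$\omega\in[\Phi,\Phi]$. All the elements $\zeta^k(\omega)$ lie in
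$[\Phi,\Phi]$, on which $e$ vanishes. Each automorphism $X^{k+1}*y$ commutes
with $a$. Therefore (\ref{zeta}) gives, by induction on $k$,
$$
\overline{\zeta^k(\omega)}=X^{k+1}*y .
$$
The statement now follows from (\ref{zetalength}).

\item
We have $axa=x^{-1}=(ac,ca)$ and
$$
cx^{-1}=(a,d)(ac,ca)=(c,ba).
$$
Hence
$$
[ca,x]=c\,(axa)\,c\,x^{-1}=(cx^{-1})^2=(1,baba)=(1,x^{-1}).
$$
Since $x=(ca,ac)$, it follows that
$$
[x,0*x]=([ca,x],1)=01*x^{-1},\qquad\mbox{that is,}\qquad[0*x,x]=01*x .
$$
Conjugation by $b$ takes $01*x$ to $00*x$. Conjugation by $a$ takes these two
elements to $11*x$ and $10*x$. As $K$ is normal in $G$, each of the four
elements is a commutator of two elements of $K$.

\item
If $\xi$ is singular for $gh$, then $\xi$ is singular for $h$ or $h(\xi)$ is
singular for $g$. So $N(gh)\le N(g)+N(h)$. Since $N(a)=0$ and
$N(b)=N(c)=N(d)=1$, we get $N(g)\le l(g)$. Consequently, for every $k$,
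\begin{equation}\label{Nsum}
N(g)=\sum_{u\in X^k}N(g_u)\le\sum_{u\in X^k}l(g_u).
\end{equation}

We estimate this sum with the weights of \cite{Ba}. Give $a,b,c,d$ the weights
$$
m_a=1-\eta^3,\qquad m_b=\eta^3,\qquad m_c=1-\eta^2,\qquad m_d=1-\eta,
$$
and let $\|g\|$ be the least weight of a word representing $g$. This length is
comparable to $l$. The equation for $\eta$ gives $m_b=m_c+m_d$ and
$$
m_a+m_c=\eta(m_a+m_b),\quad m_a+m_d=\eta(m_a+m_c),\quad m_b=\eta(m_a+m_d).
$$
By the first relation, $g$ has a word of least weight in which the letter $a$
alternates with letters from $\{b,c,d\}$. By the other three, a letter
$s\in\{b,c,d\}$ contributes total weight $\eta(m_a+m_s)$ to the words for $g_0$
and $g_1$. The letter $a$ contributes nothing. Therefore
$$
\|g_0\|+\|g_1\|\le\eta\,(\|g\|+m_a).
$$
Iterating this inequality, we obtain
$$
\sum_{u\in X^k}\|g_u\|\le\eta^k\|g\|+m_a\sum_{i=0}^{k-1}2^i\eta^{k-i}
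\le\eta^k\|g\|+2^k .
$$
For $g\ne1$, choose $k$ such that $\lambda^k\le l(g)<\lambda^{k+1}$. Since
$\eta\lambda=2$, inequality (\ref{Nsum}) yields
$N(g)\le C2^k\le C\,l(g)^\alpha$.
\proofend
\end{enumerate}

\end{document}
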